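\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Prob{\mathbb{P}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Pseudorandom generators from shared tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A product test is a function $\prod_{i=1}^n f_i(x_i)$ on $[m]^n$ whose factors take values in the complex unit disk. We construct an explicit generator that fools all product tests with error $\eps$ and has seed length
$$ O\left( \log(mn) + \log\frac{1}{\eps} \log\log\frac{1}{\eps} \right). $$
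The same bound follows for halfspaces on the cube. The previous bound was $O(\log\frac{mn}{\eps} (\log\log\frac{mn}{\eps})^2)$. We then fool read-once branching programs of width three over an arbitrary alphabet $[m]$, with constant error and seed length $O(\log m + \log n (\log\log n)^2)$. A nearly logarithmic seed appears to have been known only for $m=2$, and in that case we shorten it to $O(\log n \log\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $m \geq 2$, $n \geq 4$ and $0 < \eps \leq 1/4$, and write $[m] \coloneqq \{1,\dots,m\}$. A random vector $X \in [m]^n$ \emph{fools} a function $f$ on $[m]^n$ with error $\eps$ if
$$ |\E f(X) - \E f| \leq \eps, $$
where $\E f$ is the mean of $f$ under the uniform distribution. We call $X$ an \emph{explicit generator of seed length $s$} if it is a function of $s$ uniform random bits, and any given coordinate of $X$ can be computed from these bits in time polynomial in $s + \log(mn)$. Logarithms are to base two. The notations $A \ll B$ and $A = O(B)$ both mean that $|A|$ is at most an absolute constant times $B$.

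A \emph{product test}, also called a Fourier shape, is a function
\begin{equation}\label{product}
 f(x) = \prod_{i=1}^n f_i(x_i)
\end{equation}
in which each $f_i$ is complex-valued with $|f_i| \leq 1$. Parities are product tests. So are combinatorial rectangles (where each $f_i$ is an indicator), and the exponentials $\exp(i\xi \sum_j g_j(x_j))$, whose means determine the law of a sum of independent variables. A random sample of polynomially many points fools all product tests, so that a seed of length $O(\log\frac{mn}{\eps})$ suffices non-explicitly. Matching this explicitly has been open since \cite{eglnv}, even for rectangles.

This problem is the source of the recent Maclaurin type inequalities for variables of arbitrary sign. If the means $\mu_i \coloneqq \E f_i$ are non-zero, then
$$ f(x) = \Big(\prod_{i=1}^n \mu_i\Big) \sum_{\ell=0}^n S_\ell(y), \qquad y_i \coloneqq \frac{f_i(x_i)}{\mu_i} - 1, $$
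where $S_\ell$ is the elementary symmetric polynomial of degree $\ell$. Limited independence controls only the first few terms of this sum. Following \cite{gmrtv}, Gopalan and Yehudayoff \cite{gy} showed for real $y$ that two consecutive terms control all later ones. They used this to fool rectangles with seed length $O((\log\log n + \log\frac{m}{\eps}) \log\log\frac{m}{\eps})$, and their inequality went on to play a role in the generators of \cite{mrt, dhh}. Its optimal form was found by Tao \cite{tao}. As he notes, however, sharpening the inequality has only a small effect on these applications. We shall instead change the generators.

For general product tests, Gopalan, Kane and Meka \cite{gkm} obtained the seed length
\begin{equation}\label{gkm-bound}
 O\left( \log\frac{mn}{\eps} \left(\log\log\frac{mn}{\eps}\right)^2 \right).
\end{equation}
Our first result removes one of the two iterated logarithms in \eqref{gkm-bound}, and detaches the other from $m$ and $n$.

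\begin{theorem}[Product tests]\label{thm-product}
There is an explicit generator of seed length
$$ O\left( \log(mn) + \log\frac{1}{\eps} \log\log\frac{1}{\eps} \right) $$
that fools every product test on $[m]^n$ with error $\eps$.
\end{theorem}

In particular, the seed length has the optimal order $\log(mn)$ whenever $\log\frac1\eps \ll \log(mn)/\log\log(mn)$. For rectangles, the corresponding statement follows from \cite{gy, lu}; see \cite{chl}.

\begin{corollary}[Halfspaces]\label{cor-half}
There is an explicit generator of seed length $O(\log n + \log\frac1\eps \log\log\frac1\eps)$ that fools, with error $\eps$, every halfspace $1_{a_1x_1+\dots+a_nx_n \geq \theta}$ on $\{-1,1\}^n$.
\end{corollary}

The earlier bounds here were $O(\log n + \log^2\frac1\eps)$, due to Meka and Zuckerman \cite{mz}, and \eqref{gkm-bound} with $m=2$. Corollary \ref{cor-half} matches what Kothari and Meka \cite{km} achieved in the easier spherical setting.

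We now pass to products of matrices. A \emph{(read-once branching) program} of width $w$ over $[m]$ has state space $[w]$. It reads $x_1,\dots,x_n \in [m]$ in that order, applying at time $t$ a map $B_t(x_t) \colon [w] \to [w]$ to its state. It starts from a fixed state and outputs $0$ or $1$ according to the final state. For bounded $w$ and constant error, the generators of Nisan \cite{nisan} and Impagliazzo, Nisan and Wigderson \cite{inw} give seed length $O(\log m + \log^2 n)$. Programs of width two are linear combinations of $O(n)$ product tests, and for $m=2$ they are fooled by small-bias distributions, an observation of Saks and Zuckerman (see \cite{bdvy}).

Width three is considerably harder. For $m=2$, Meka, Reingold and Tal \cite{mrt} obtained seed length $\log n \log\frac1\eps$ up to several factors of $\log\log\frac n\eps$, by a long argument involving many rounds of pseudorandom restrictions. We are not aware of a nearly logarithmic bound for larger alphabets. Our second result supplies one.

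\begin{theorem}[Width three]\label{thm-width}
Set $\Lambda \coloneqq \log n \cdot \log\frac{\log n}{\eps}$. There is an explicit generator that fools all programs of width three and length $n$ over $[m]$ with error $\eps$, and has seed length
\begin{itemize}
\item[(i)] $O(\Lambda)$, if $m=2$;
\item[(ii)] $O(\log m + \Lambda \log \Lambda)$, for arbitrary $m$.
\end{itemize}
\end{theorem}

The bound in (i) is the one that Braverman, Rao, Raz and Yehudayoff \cite{brry} proved under the additional hypothesis that the program is regular.

Both theorems come from generators of the form
\begin{equation}\label{table}
 X_i = T(i, \text{label of } i).
\end{equation}
Here $T$ is a single pseudorandom table, and the labels are produced by a second generator. Such tables were used in \cite{gmrtv, gy, gkm} to shrink the alphabet of a test. In \cite{gkm} the dimension is reduced by a separate hashing step, which enlarges the alphabet again, and the nesting of the two reductions causes the square in \eqref{gkm-bound}. We let all the coordinates in a hash bucket share one label. This reduces the alphabet and the dimension together, at a cost controlled by Lemma \ref{table-lem} below.

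For width three, the table and the labels have different tasks. A program that still remembers its initial state turns out to be close to a short combination of product tests (Lemma \ref{slow-lem}), and these are fooled by the table. The labels come from the generator of \cite{inw}, run with a rather large error. They serve to decouple the last such stretch of the program from everything before it.

\begin{remark}
We do not reach the optimal seed length $O(\log\frac{mn}{\eps})$ in either theorem. In Theorem \ref{thm-product} the gap is at most one factor of $\log\log\frac1\eps$. Theorem \ref{thm-width} does not improve on \cite{inw} when $\eps$ is polynomially small, and, unlike some of the results of \cite{mrt}, it requires the order of the variables to be known.
\end{remark}

\section{Preliminary bounds}\label{prelim-sec}

A random function between finite sets is \emph{$k$-wise independent} if its values at any $k$ or fewer distinct points are independent and uniform. When the domain and range have size at most $2^b$, and the size of the range is a power of two, such a function can be generated explicitly from $kb$ bits by evaluating a random polynomial over $\F_{2^b}$. If $k \geq 4$ is even and $Z$ is a sum of $k$-wise independent $[0,1]$-valued variables, with $\E Z \geq k$, then
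\begin{equation}\label{tail}
 \Prob\left( |Z - \E Z| \geq \frac{\E Z}{2} \right) \leq 8 \left( \frac{8k}{\E Z} \right)^{k/2}.
\end{equation}
This is a special case of the bound $\Prob(|Z-\E Z| \geq A) \leq 8 ((k \E Z + k^2)/A^2)^{k/2}$ of Bellare and Rompel \cite{br}.

A random vector $Z \in \F_2^N$ is \emph{$\gamma$-biased} if it fools every character $z \mapsto (-1)^{\xi \cdot z}$ with error $\gamma$. There are explicit $\gamma$-biased generators of seed length $O(\log\frac{2N}{\gamma})$ \cite{nn, aghp}. They yield the following version of the construction in \cite{inw}. A \emph{dyadic interval} is a set of the form $\{a2^j+1,\dots,(a+1)2^j\}$.

\begin{lemma}[Recycling a seed]\label{inw-lem}
Let $b, d \geq 1$ and $0 < \lambda < 1$. There is an explicit generator $Y \in (\F_2^b)^{2^d}$ of seed length $b + O(d \log\frac{2bd}{\lambda})$ with the following properties. Each $Y_i$ is uniform. If $I, J$ are the two halves of a dyadic interval, and $\phi, \psi$ are functions of $(Y_i)_{i \in I}$, $(Y_i)_{i \in J}$ respectively with $|\phi|, |\psi| \leq 1$, then
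\begin{equation}\label{mixing}
 |\E \phi\psi - \E\phi\, \E\psi| \leq \lambda.
\end{equation}
\end{lemma}

\begin{proof}
Let $G_0$ be the identity on $\F_2^b$. Given $G_j$, with seed $z \in \F_2^{s_j}$, let $G_{j+1}$ output $G_j(z)$ followed by $G_j(z+Z)$, where $Z \in \F_2^{s_j}$ is an independent $\lambda$-biased vector. Then $s_{j+1} \leq s_j + O(\log\frac{2s_j}{\lambda})$, so by induction $Y \coloneqq G_d$ has the stated seed length. The restriction of $Y$ to a dyadic interval of length $2^j$ has the law of $G_j$. Viewing $\phi,\psi$ as functions of the seed of $G_j$, we have
$$ \E \phi(z)\psi(z+Z) = \sum_\xi \hat\phi(\xi) \hat\psi(\xi)\, \E (-1)^{\xi \cdot Z}. $$
The terms with $\xi \neq 0$ contribute at most $\lambda$, by Cauchy--Schwarz and Plancherel.
\end{proof}

Both of our arguments truncate a product by a device that we take from Forbes and Kelley \cite{fk}. Let $A_i, D_i$, $i \in [n]$, be scalars or square matrices. For $J \subset [n]$, write $A_i^J \coloneqq D_i$ if $i \in J$, and $A_i^J \coloneqq A_i$ otherwise. Expand $\prod_i (A_i+D_i)$ from left to right, and stop expanding a term once it contains $k$ of the factors $D_i$. This gives
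\begin{equation}\label{expand}
 \prod_{i=1}^n (A_i + D_i) = \sum_{|J| < k} \prod_{i=1}^n A_i^J + \sum_{|J|=k}\ \prod_{i \leq \max J} A_i^J \prod_{i > \max J} (A_i+D_i).
\end{equation}

For a product test \eqref{product}, we write $\mu_i \coloneqq \E f_i$ and $\sigma_i^2 \coloneqq \E|f_i - \mu_i|^2$, and call $V \coloneqq \sum_i \sigma_i^2$ the \emph{total variance}. Since $|\mu_i|^2 + \sigma_i^2 \leq 1$, we have
\begin{equation}\label{small-mean}
 |\E f| \leq e^{-V/2}.
\end{equation}
The next lemma is the key to Theorem \ref{thm-product}.

\begin{lemma}[Shared labels]\label{table-lem}
Let $f$ be a product test on $\Sigma^n$ for a finite alphabet $\Sigma$, and let $h \colon [n] \to [t]$ be a map. Let $T \colon [n] \times [R] \to \Sigma$ be $2k$-wise independent, and let $r \in [R]^t$ be uniform and independent of $T$. Then
\begin{equation}\label{table-1}
 \left| \E \prod_{i=1}^n f_i(T(i, r_{h(i)})) - \prod_{i=1}^n \mu_i \right| \leq \Delta(h),
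\end{equation}
where
$$ \Delta(h)^2 \coloneqq nR \sum_{|J|=k} R^{-|h(J)|} \prod_{i \in J} \sigma_i^2. $$
If $h$ is injective, or is a $k$-wise independent random map to $[R]$, then
\begin{equation}\label{table-2}
 \E \Delta(h) \leq (nR)^{1/2} \left( \frac{V}{R} \right)^{k/2}.
\end{equation}
\end{lemma}

\begin{proof}
To prove \eqref{table-1}, reorder the coordinates so that $h$ is non-decreasing. Apply \eqref{expand} with $A_i \coloneqq \mu_i$ and $D_i \coloneqq f_i(T(i,r_{h(i)})) - \mu_i$. In the first sum, every term with $J \neq \emptyset$ has mean zero, so that sum has mean $\prod_i \mu_i$. The second sum is $\sum_{j=1}^n H_j K_j$, where
$$ H_j \coloneqq \sum_{\substack{|J|=k \\ \max J = j}}\ \prod_{i \leq j} A_i^J, \qquad K_j \coloneqq \prod_{i > j} f_i(T(i,r_{h(i)})). $$
The factor $H_j$ involves only the labels $r_a$ with $a \leq h(j)$, and $K_j$ involves only those with $a \geq h(j)$. Thus $H_j$ and $K_j$ are independent once we condition on $T$ and $r_{h(j)}$. As $|K_j| \leq 1$, Cauchy--Schwarz gives
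$$ |\E H_j K_j|^2 \leq \E \left| \E(H_j \mid T, r_{h(j)}) \right|^2 = \E H_j(T,r) \overline{H_j(T,r')}, $$
where $r'$ is obtained from $r$ by resampling every label except $r_{h(j)}$.

Expand the right-hand side as a sum over pairs $J, J'$, and take the expectation in $T$ first. Each term involves at most $2k$ entries of $T$, and so vanishes if some entry occurs in it only once. The surviving terms have $J = J'$ and $r_a = r'_a$ for all $a \in h(J)$. The latter event has probability $R^{1-|h(J)|}$, since $h(j) \in h(J)$. As $|\mu_i| \leq 1$, we conclude that
$$ |\E H_j K_j|^2 \leq \sum_{\substack{|J|=k \\ \max J = j}} R^{1-|h(J)|} \prod_{i \in J} \sigma_i^2. $$
Summing in $j$ with Cauchy--Schwarz, we obtain \eqref{table-1}.

For \eqref{table-2}, we claim that $\E R^{-|h(J)|} \leq k!/R^k$ when $|J|=k$. This is clear if $h$ is injective. In the random case, reveal the values of $h$ on $J$ one at a time. The $j^{\mathrm{th}}$ value contributes a factor $1/R$ if it is new, and a factor $1$ otherwise. The second alternative has probability at most $(j-1)/R$, so the conditional mean of the factor is at most $j/R$. This proves the claim. Finally, the classical Maclaurin inequality gives
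$$ S_k(\sigma_1^2,\dots,\sigma_n^2) \leq \binom{n}{k} \left(\frac{V}{n}\right)^k \leq \frac{V^k}{k!}. $$
Hence $\E\Delta(h)^2 \leq nR (V/R)^k$, and \eqref{table-2} follows.
\end{proof}

\section{Proof of Theorem \ref{thm-product}}\label{product-sec}

Let $L$ be an integer larger than a suitable absolute constant; we aim for an error of $O(2^{-L})$. A \emph{$w$-generator} will mean a generator with $2^w$ coordinates, each in $\F_2^w$. Its \emph{error} is the least $\eta$ for which it fools all product tests with error $\eta$. We first show that $w$ can be doubled cheaply.

\begin{proposition}[Doubling step]\label{double}
Let $u \geq 4 \log L$ be an integer, and let $Y$ be a $4u$-generator with error $\eta$. Then, using $O(L+u)$ further random bits, one can construct an $8u$-generator $X$ with error at most $\eta + O(2^{-L-u})$. Each coordinate of $X$ is computed from these bits and one coordinate of $Y$, in time polynomial in $L+u$.
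\end{proposition}

\begin{proof}
Set $k \coloneqq 2\lceil 20 + 4L/u \rceil$. Since $L$ is large, we have
\begin{equation}\label{k-bounds}
 40u + 8L \leq uk \ll u+L, \qquad 8k \leq L^2 \leq 2^{u/2}.
\end{equation}
We choose the following objects, each of them $2k$-wise independent, independently of one another and of $Y$:
\begin{itemize}
\item a hash function $h \colon [2^{8u}] \to [2^{3u}]$;
\item for $a = 0,\dots,6$, a function $[2^{8u}] \to \F_2^{au}$, whose zero set we call $\Omega_a$ (thus $\Omega_0 = [2^{8u}]$);
\item for $a=0,\dots,6$, a table $T_a \colon [2^{8u}] \times \F_2^{3u} \to \F_2^{8u}$;
\item a table $T' \colon [2^{3u}] \times \F_2^{4u} \to (\F_2^{3u})^7$.
\end{itemize}
This takes $O(uk) = O(L+u)$ bits. For $j \in [2^{3u}]$ and $i \in [2^{8u}]$, define
$$ r_j = (r_{j,0},\dots,r_{j,6}) \coloneqq T'(j, Y_j), \qquad X_i \coloneqq \sum_{a :\, i \in \Omega_a} T_a(i, r_{h(i),a}). $$

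Let $f$ be a product test, with total variance $V \leq 2^{8u}$. When $h$, the $\Omega_a$ and the $T_a$ are fixed, $f(X)$ is a product test in the variables $r_j$, and its total variance as such is at most $2^{3u}$. When $T'$ is also fixed, it is a product test in the $Y_j$. We may therefore replace $Y$ by a uniform vector, at a cost of $\eta$. We may then replace the $r_j$ by independent uniform variables. By Lemma \ref{table-lem}, applied to $T'$ with the identity map and $R = 2^{4u}$, this costs at most
$$ 2^{7u/2} 2^{-uk/2} \leq 2^{-L-u}. $$
It remains to show that $\E f(X) = \E f + O(2^{-L-u})$ when the $r_{j,a}$ are independent and uniform.

If $V \leq 2^{2u}$, put $a \coloneqq 0$. Otherwise choose $a \in \{1,\dots,6\}$ with $2^u < 2^{-au} V \leq 2^{2u}$. Write $V_a \coloneqq \sum_{i \in \Omega_a} \sigma_i^2$. Condition on everything except $T_a$ and the labels $(r_{j,a})_j$. Then
$$ f(X) = c \prod_{i \in \Omega_a} f_i\big(z_i + T_a(i, r_{h(i),a})\big) $$
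for some fixed shifts $z_i$ and some fixed $c$ with $|c| \leq 1$. If $a=0$ then $c=1$. Shifting $f_i$ does not alter $\mu_i$ or $\sigma_i$. So by \eqref{table-1}, with $R = 2^{3u}$, the conditional mean of $f(X)$ differs from
\begin{equation}\label{main-term}
 c \prod_{i \in \Omega_a} \mu_i
\end{equation}
by at most a quantity $\Delta$ that depends only on $h$ and $\Omega_a$. For any $\Omega_a$ with $V_a \leq 2^{2u+1}$, we see from \eqref{table-2} and \eqref{k-bounds} that
\begin{equation}\label{delta-small}
 \E_h \Delta \leq 2^{11u/2} 2^{-(u-1)k/2} \leq 2^{11u/2} 2^{-uk/4} \leq 2^{-L-u}.
\end{equation}
If $a=0$, then \eqref{main-term} equals $\E f$, and we are done.

Now suppose that $a \geq 1$. The mean of $V_a$ is $2^{-au}V$. By \eqref{tail} and \eqref{k-bounds}, we have $2^{u-1} \leq V_a \leq 2^{2u+1}$ outside an event of probability at most $8 \cdot 2^{-uk/4} \ll 2^{-L-u}$. For such $\Omega_a$ the bound \eqref{delta-small} applies. Also, by \eqref{small-mean}, both \eqref{main-term} and $\E f$ have magnitude at most $\exp(-2^{u-2})$. This is $O(2^{-L-u})$ because $2^u \geq L^4$, and the claim follows.
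\end{proof}

We can now prove Theorem \ref{thm-product}. Let $w_0$ be the least power of two with $w_0 \geq 32 \log L$. Let $w_1$ be the least power of two with $w_1 \geq \max(w_0, \log(mn) + L)$.

Apply Lemma \ref{inw-lem} with $b = d = w_0$ and $\lambda = 2^{-L-w_0}$. This gives a $w_0$-generator of seed length $O(L \log L)$. Using \eqref{mixing} once for each of the $2^{w_0}-1$ dyadic intervals of length greater than one, we see that its error is at most $2^{-L}$.

Next apply Proposition \ref{double} with $8u = 2w_0, 4w_0, \dots, w_1$ in turn. The result is an explicit $w_1$-generator with error $O(2^{-L})$. There are $O(\log L)$ steps with $u \leq L$, each using $O(L)$ bits. The remaining steps use $O(u)$ bits each, and hence $O(w_1)$ bits in total. The seed length is therefore $O(\log(mn) + L \log L)$.

Finally, keep the first $n$ coordinates, read them as integers, and reduce them modulo $m$. A product test on $[m]^n$ pulls back to a product test under this map, and its mean changes by $O(nm2^{-w_1}) = O(2^{-L})$. Theorem \ref{thm-product} follows on taking $L \coloneqq \lceil \log\frac1\eps \rceil + C$ for a large constant $C$.

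\begin{proof}[Proof of Corollary \ref{cor-half}]
We combine the Fourier reduction of \cite{gkm} with a rounding of the weights in the style of \cite{servedio}. It suffices to obtain error $O(\eps)$. Let $g$ be the halfspace. After perturbing $\theta$ and the weights, and permuting the coordinates, we may assume that $|a_1| \geq \dots \geq |a_n| > 0$.

Put $K \coloneqq \min(n, \lceil \eps^{-2} \rceil)$, and rescale so that $|a_K| = n$. Let $s(x)$ be obtained from $\sum_{i > K} a_i x_i$ by rounding each weight to a nearest integer, so that $|s(x)| \leq n^2$. If $K=n$, put $g^\pm \coloneqq g$. Otherwise let $g^\pm$ be the indicator of the event
$$ \sum_{i \leq K} a_i x_i + s(x) \geq \theta \mp \frac{n}{2}. $$
Then $g^- \leq g \leq g^+$, and $g^+ \neq g^-$ only where $|\sum_i a_i x_i - \theta| \leq n$. By the Erd\H{o}s--Littlewood--Offord inequality \cite{erdos}, a sum of $K$ randomly signed numbers of magnitude at least $n$ lies in a given interval of length $2n$ with probability $O(K^{-1/2})$. Thus $\E(g^+ - g^-) \ll \eps$ in either case, and it is enough to fool $g^+$ and $g^-$.

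Fix the sign. There is an affine form $\ell$ in $x_1,\dots,x_K,s(x)$ with $\ell \geq 0$ where $g^\pm = 1$, and $\ell \leq -1$ where $g^\pm = 0$. These conditions are linear inequalities in the $K+2$ coefficients of $\ell$, with integer data bounded by $n^2$. Applying Cramer's rule to a basic solution and clearing the denominator, we may take $\ell$ to have integer coefficients, with $|\ell| \leq W$ on the cube for an integer $W \geq 2$ obeying $\log W \ll K \log n$.

The Fourier coefficients of the indicator of an interval in $\Z/(2W+1)\Z$ have $\ell^1$ norm $O(\log W)$. Hence $g^\pm$ is a linear combination of the product tests $\exp(2\pi i j \ell/(2W+1))$, with coefficients of total magnitude $O(\eps^{-2} \log n)$. Now apply Theorem \ref{thm-product} with error $\eps^3/\log n$. The resulting seed length is $O(\log n + \log\frac1\eps \log\log\frac1\eps)$.
\end{proof}

\begin{remark}
In the same way, Theorem \ref{thm-product} with error $\eps M^{-1/2}$ and Plancherel's theorem show that the law of any sum $\sum_i g_i(x_i)$, with $g_i \colon [m] \to \Z/M\Z$, can be matched to within $\eps$ in total variation by a seed of length $O(\log(mn) + \log\frac M\eps \log\log\frac M\eps)$. This covers the modular tests and combinatorial shapes of \cite{gkm}.
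\end{remark}

\section{Proof of Theorem \ref{thm-width}}\label{width-sec}

We prove the two parts together. An \emph{atom} will mean a character of $\F_2^n$ in part (i), and a real-valued product test in part (ii). For a real function $F$ on $[m]^n$, let $\|F\|_*$ be the infimum of $\sum_\alpha |c_\alpha|$ over all representations $F = \sum_\alpha c_\alpha \phi_\alpha$ with atoms $\phi_\alpha$. In both settings we have
$$ \|FG\|_* \leq \|F\|_* \|G\|_*, $$
and $\|F\|_* \leq 1$ whenever $F$ depends on one coordinate and $|F| \leq 1$.

Identify each map $B_t(x_t)$ with a $3 \times 3$ stochastic matrix of zeroes and ones. For an interval $I$, write
$$ B_I(x) \coloneqq \prod_{t \in I} B_t(x_t), \qquad M_I \coloneqq \E B_I. $$
The oscillation of a vector is its largest entry minus its smallest. For a stochastic matrix $M$, let $\tau(M)$ be the largest oscillation of $Mq$ over $q \in [0,1]^3$. Equivalently, $\tau(M)$ is the largest total variation distance between two rows of $M$. Clearly $\tau(M) \leq 1$ and $\tau(MM') \leq \tau(M)\tau(M')$. Thus $\tau(M_I)$ cannot decrease when $I$ is replaced by a subinterval.

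We first treat intervals over which the program does not forget its initial state. On such an interval the computation mostly stays on one of two ``sides'', and on each side it has only two states available.

\begin{lemma}[Programs that remember]\label{slow-lem}
Let $0 < \delta \leq 1/2$, and let $I \subset [n]$ be an interval with $\tau(M_I) \geq \delta$. Then for each entry $F$ of $B_I$ there are functions $P, W$ such that
$$ |F - P| \leq W \text{ pointwise}, \qquad \E W \leq \delta, \qquad \|P\|_* + \|W\|_* \leq n^{O(\log\frac1\delta)}. $$
\end{lemma}

\begin{proof}
Relabel so that $I = [N]$. Choose $q_N \in [0,1]^3$ such that $M_I q_N$ has oscillation at least $\delta$, and define $q_{t-1} \coloneqq M_{\{t\}} q_t$ for $t = N,\dots,1$. Let $q_t^+$ and $q_t^-$ be the largest and smallest entries of $q_t$, attained at states $v_t^+$ and $v_t^-$, and put $\omega_t \coloneqq q_t^+ - q_t^-$. Every entry of $q_{t-1}$ is an average of entries of $q_t$. Hence $q_t^+$ is non-decreasing in $t$, $q_t^-$ is non-increasing, and
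$$ \delta \leq \omega_0 \leq \omega_1 \leq \dots \leq \omega_N \leq 1. $$
In particular $v_t^+ \neq v_t^-$.

Group the times $0,\dots,N$ according to the integer $j$ for which $0.9^{j+1} < \omega_t \leq 0.9^j$. This divides them into $\rho \ll \log\frac1\delta$ intervals, which we call \emph{epochs}. Call the step $t \in [N]$ \emph{calm} if the times $t-1$ and $t$ lie in the same epoch. All but $\rho - 1$ steps are calm.

We now lift the program to width four by recording a side. The lifted states at time $t$ are the pairs
$$ (v,+) \text{ with } v \neq v_t^-, \qquad (v,-) \text{ with } v \neq v_t^+. $$
The first component evolves as before. The side stays the same whenever this is allowed, and changes otherwise; we call such a transition a \emph{crossing}. Thus a crossing from side $+$ ends at $(v_t^-,-)$, and a crossing from side $-$ ends at $(v_t^+,+)$. Let $\tilde B_t(x_t)$ be the resulting $4 \times 4$ stochastic matrices. Then
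$$ F = \mathbf{e}^\top \Big( \prod_{t=1}^N \tilde B_t(x_t) \Big) \mathbf{g} $$
for some standard basis vector $\mathbf{e}$ and some $\mathbf{g} \in \{0,1\}^4$.

For calm $t$, let $A_t(x_t)$ be obtained from $\tilde B_t(x_t)$ by turning back every crossing: a crossing from side $+$ is redirected to $(v_t^+,+)$, and a crossing from side $-$ to $(v_t^-,-)$. For the other $t$, put $A_t \coloneqq \tilde B_t$. Set $D_t \coloneqq \tilde B_t - A_t$. In the notation of \eqref{expand}, define
$$ P \coloneqq \sum_{|J| < k} \mathbf{e}^\top \Big( \prod_{t=1}^N A_t^J \Big) \mathbf{g}, \qquad W \coloneqq \sum_{|J| = k} \mathbf{e}^\top \Big( \prod_{t=1}^N |A_t^J| \Big) \mathbf{1}. $$
Here absolute values are taken entrywise, $\mathbf 1$ is the all-ones vector, and
$$ k \coloneqq \left\lceil \log \frac{11^\rho}{\delta} \right\rceil \ll \log\frac1\delta. $$
The matrices $\tilde B_t$ and $A_t$ are stochastic. So $(\prod_{t > \max J} \tilde B_t) \mathbf{g}$ has entries in $[0,1]$, while $(\prod_{t > \max J} A_t) \mathbf{1} = \mathbf{1}$. It now follows from \eqref{expand} that $|F-P| \leq W$.

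Next we bound $\E W$. Put $Q_t \coloneqq \E(A_t + 2|D_t|)$. Expanding the product of the $Q_t$, and using the independence of the $x_t$, we have
\begin{equation}\label{gen}
 2^k\, \E W \leq \mathbf{e}^\top \Big( \prod_{t=1}^N Q_t \Big) \mathbf{1}.
\end{equation}
Fix an epoch, with last time $t_*$. For $t$ in this epoch and any $v \in [3]$, define
$$ \Phi_t(v,+) \coloneqq 1 + 10\, \frac{q_{t_*}^+ - q_t(v)}{\omega_{t_*}}, \qquad \Phi_t(v,-) \coloneqq 1 + 10\, \frac{q_t(v) - q_{t_*}^-}{\omega_{t_*}}. $$
The interval $[q_t^-, q_t^+]$ lies inside $[q_{t_*}^-, q_{t_*}^+]$ and has at least nine tenths of its length. Therefore $1 \leq \Phi_t \leq 11$, and
\begin{equation}\label{phi}
 \Phi_t(v_t^+,+),\ \Phi_t(v_t^-,-) \leq 2, \qquad \Phi_t(v_t^-,+),\ \Phi_t(v_t^+,-) \geq 10.
\end{equation}
Regard $\Phi_t$ as a vector indexed by the four lifted states. We claim that
\begin{equation}\label{super}
 Q_t \Phi_t \leq \Phi_{t-1}
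\end{equation}
entrywise, for each calm step $t$ in the epoch.

By symmetry it suffices to check this at a state $(v,+)$. Let $v'$ be the image of $v$ under $B_t(x_t)$. By the definition of $q_{t-1}$, we have $\Phi_{t-1}(v,+) = \E \Phi_t(v',+)$. If $v' \neq v_t^-$, then the $(v,+)$ entry of $(A_t + 2|D_t|)\Phi_t$ is exactly $\Phi_t(v',+)$. If $v' = v_t^-$, then by \eqref{phi} this entry is
$$ 3\Phi_t(v_t^+,+) + 2\Phi_t(v_t^-,-) \leq 10 \leq \Phi_t(v',+). $$
Averaging in $x_t$ gives \eqref{super}.

Iterating \eqref{super}, we see that the product of the $Q_t$ over the calm steps of an epoch has row sums at most $11$. The remaining $Q_t$ are stochastic. Thus the right-hand side of \eqref{gen} is at most $11^\rho$, and $\E W \leq \delta$ by the choice of $k$.

It remains to bound the norms. For calm $t$ the matrix $A_t$ preserves sides, and each side has two states. Label these $\pm 1$. Along a run of calm steps, started at a fixed state and evolving by the $A_t$, the label $z_t$ then obeys a recursion
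$$ z_t = \alpha_t(x_t) z_{t-1} + \beta_t(x_t) $$
with $\alpha_t, \beta_t$ valued in $\{-1,0,1\}$. Hence $\|z_t\|_* \leq \|z_{t-1}\|_* + 1$. Each entry of the product of the $A_t$ along the run is zero or has the form $(1 \pm z_t)/2$, and so has norm at most $n+1$.

Now cut a term of $P$ or $W$ at the steps that lie in $J$ or are not calm. This leaves at most $k+\rho+1$ runs as above, and at most $k+\rho$ single matrices, whose entries have norm at most one. As all the matrices are $4 \times 4$, the term has norm $n^{O(k+\rho)}$. There are at most $(n+1)^k$ terms, and the lemma follows.
\end{proof}

We now construct the generator. Appending identity steps, we may assume that $n = 2^d$. Put $\delta \coloneqq c_0\eps/d$ for a small absolute constant $c_0>0$. Let $H = n^{O(\log\frac1\delta)}$, with $H \geq 1$, be the bound on the norms in Lemma \ref{slow-lem}, and set
$$ \gamma \coloneqq \frac{\delta^2}{4H^2}, \qquad b \coloneqq \left\lceil \log \frac{n}{\gamma} \right\rceil. $$
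Both $\log\frac1\gamma$ and $b$ are $O(\Lambda)$.

Let $Y \in (\F_2^b)^n$ be given by Lemma \ref{inw-lem} with $\lambda = \delta$. Its seed length is $O(\Lambda)$. Independently, let $T \colon [n] \times \F_2^b \to [m]$ be a table that fools, with error $\gamma$, every atom in its $n2^b$ entries. In part (i) we take $T$ to be $\gamma$-biased, which needs $O(\Lambda)$ bits. In part (ii) we take $T$ from Theorem \ref{thm-product}, which needs $O(\log m + \Lambda\log\Lambda)$ bits. As in \eqref{table}, the generator is
$$ X_i \coloneqq T(i, Y_i). $$
It is explicit and has the required seed length.

We first show that for a typical table, averaging over the labels alone gives nearly the correct mean for an atom $\phi$. Write $\mu \coloneqq \E\phi$. Let $Y'$ be an independent copy of $Y$, and put $X'_i \coloneqq T(i,Y'_i)$. For every value of $Y$ we have $|\E_T \phi(X) - \mu| \leq \gamma$. Outside an event of probability at most $n2^{-b} \leq \gamma$, we have $Y_i \neq Y'_i$ for all $i$. In that case $X$ and $X'$ are read from disjoint sets of entries, so $\phi(X)\phi(X')$ is an atom in the entries of $T$ with uniform mean $\mu^2$. Consequently
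$$ \E_T \left( \E_Y \phi(X) - \mu \right)^2 = \E \phi(X)\phi(X') - 2\mu\, \E\phi(X) + \mu^2 \leq 4\gamma. $$
By Cauchy--Schwarz and the triangle inequality, any real function $G$ therefore obeys
\begin{equation}\label{typical}
 \E_T \left| \E_Y G(X) - \E G \right| \leq 2\gamma^{1/2} \|G\|_* = \frac{\delta}{H} \|G\|_*.
\end{equation}

For an interval $I$, let $\hat M_I \coloneqq \E_Y B_I(X)$. This is a stochastic matrix depending on $T$. Let $\|M\|$ denote the largest $\ell^1$ norm of a row of $M$. This norm is submultiplicative, and equals one on stochastic matrices.

Suppose that $\tau(M_I) \geq \delta$, and let $F, P, W$ be as in Lemma \ref{slow-lem}. Applying \eqref{typical} to $P$ and $W$, we find that
$$ \E_T |\E_Y F(X) - \E F| \leq \E_T |\E_Y P(X) - \E P| + \E W(X) + \E W \leq 3\delta. $$
Summing over the nine entries, we obtain
\begin{equation}\label{good-piece}
 \E_T \|\hat M_I - M_I\| \ll \delta.
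\end{equation}
This bound also holds for any interval $I$ of length one, directly from \eqref{typical}.

Let $c \in [n]$ be the largest index with $\tau(M_{[c,n]}) < \delta$, or let $c = 1$ if there is no such index. In either case, \eqref{good-piece} holds for $I = \{c\}$ and for every subinterval of $[c+1,n]$.

Bisect $[n]$, then bisect the half that contains $c$, and so on. After $d$ bisections we have a partition of $[n]$ into dyadic intervals $I_0 < I_1 < \dots < I_d$, one of which is $\{c\}$. For fixed $T$, and for the halves $I,J$ of a dyadic interval, \eqref{mixing} gives $\|\hat M_{I \cup J} - \hat M_I \hat M_J\| \ll \delta$. Applying this once for each bisection, we get
$$ \| \hat M_{[n]} - \hat M_{I_0} \hat M_{I_1} \cdots \hat M_{I_d} \| \ll d\delta. $$
We now use \eqref{good-piece} to replace $\hat M_{I_j}$ by $M_{I_j}$ for each $I_j \subset [c,n]$. This yields
$$ \E_T \| \hat M_{[n]} - U M_{[c,n]} \| \ll d\delta, $$
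where $U$ is the product of the $\hat M_{I_j}$ over the intervals to the left of $c$.

If $c=1$, then $U M_{[c,n]} = M_{[n]}$. If $c > 1$, then any two rows of $M_{[c,n]}$ are within $2\delta$ of each other in $\ell^1$. Since $U$ and $M_{[c-1]}$ are stochastic, the rows of $U M_{[c,n]}$ and of $M_{[n]} = M_{[c-1]} M_{[c,n]}$ are convex combinations of these rows. Hence $\|U M_{[c,n]} - M_{[n]}\| \leq 2\delta$. In both cases we conclude that
$$ \| \E B_{[n]}(X) - M_{[n]} \| \ll d\delta = c_0 \eps. $$
The left-hand side bounds the error in the acceptance probability, so Theorem \ref{thm-width} follows when $c_0$ is small enough.

\begin{remark}
The width enters in an essential way only at the end of the proof of Lemma \ref{slow-lem}, where each side has two states. At width four each side has three. The table would then have to fool programs of width three with polynomially small error, which Theorem \ref{thm-width} does not do with a short seed.
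\end{remark}

\end{document}
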